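# The smooth closing lemma for nonsingular volume-preserving flows in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every closed oriented three-manifold, a $C^\infty$-generic nowhere-zero divergence-free vector field has dense, and in fact equidistributed, periodic orbits. The same holds for the closed characteristics of a generic closed hypersurface in $\mathbb R^4$, or in any symplectic four-manifold with rational symplectic class. No contact form, cross-section or stabilizing form is assumed. The proof uses Taubes's method of perturbing the Seiberg–Witten equations by a large multiple of a closed two-form, with a perturbation that depends nonlinearly on the curvature.

## 1. Introduction

Let $Y$ be a closed connected oriented three-manifold. A *Hamiltonian structure* is a smooth nowhere-zero closed two-form $\omega$ on $Y$. Given a volume form, the formula $\omega=\iota_X\mathrm{vol}$ identifies Hamiltonian structures with nowhere-zero divergence-free vector fields. The *orbits* of $\omega$ are the oriented orbits of $X$. A symplectic form on a four-manifold restricts to a Hamiltonian structure on every closed oriented hypersurface.

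A real cohomology class is *rational* if it is a real multiple of a class with rational coefficients; zero is allowed. We call $\omega$ rational if $[\omega]$ is. We say that $\omega$ has *equidistributed closed orbits* if there is a sequence of finite positive combinations of closed orbits such that
$$\sum_i a_{n,i}\int_{\gamma_{n,i}}\nu\ \longrightarrow\ \int_Y\nu\wedge\omega$$
for every one-form $\nu$. This implies that the closed orbits are dense.

### Previous results

The smooth closing problem, a version of Smale's tenth problem [Sm], asks whether a $C^\infty$-small perturbation can create a closed orbit through a given open set. Pugh and Robinson [PR] proved this in the $C^1$ topology. Herman [H] showed that it fails in the $C^\infty$ topology for exact perturbations of certain irrational forms on $T^3$. The case of exact forms is recorded as open in [G], and Fish and Hofer [FH] pose the problem for hypersurfaces.

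Generic density and equidistribution are known for Reeb flows, by Irie [I1, I2]. They are also known for area-preserving surface maps, by Asaoka–Irie, Cristofaro-Gardiner–Prasad–Zhang, Edtmair–Hutchings and Prasad [AI, CPZ, EH, CPPZ, P1]. Chen [Ch] treats a class of Hamiltonians that includes the classical mechanical ones.

The strongest result I know is that of Cardona, Edtmair and Prasad [CEP], from September 2026. They assume that $\omega$ is *stable*: there is a one-form $\lambda$ with $\lambda\wedge\omega>0$ and $\ker\omega\subset\ker d\lambda$. They show that rational stable hypersurfaces, and stable volume-preserving fields, can be approximated by ones with equidistributed closed orbits. Their proof cuts $Y$ along KAM tori into contact and fibered pieces.

### New results

We remove all hypotheses of this kind.

**Theorem 1.** Let $\omega$ be a rational Hamiltonian structure. Let $\lambda,\nu$ be one-forms with $\lambda\wedge\omega>0$ everywhere and $\int_Y\nu\wedge\omega>0$. Then there are arbitrarily small $\zeta_0,\zeta_1\in\mathbb R$ such that $\omega+d(\zeta_0\lambda+\zeta_1\nu)$ has a closed orbit $\gamma$ with $\int_\gamma\nu>0$.

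Taking $\nu$ supported in a given open set gives the closing lemma. Below, "generic" means residual.

**Theorem 2.** For any volume form on $Y$, a $C^\infty$-generic nowhere-zero divergence-free vector field has equidistributed closed orbits. The same holds among the fields with any fixed rational class $[\iota_X\mathrm{vol}]$.

**Theorem 3.** Let $(M,\Omega)$ be a symplectic four-manifold.

(a) Among embeddings $\iota:Y\to M$ with $\iota^*[\Omega]$ rational, a $C^\infty$-generic one has equidistributed closed characteristics.

(b) If $[\Omega]$ is rational, then for a generic proper Hamiltonian in the Whitney $C^\infty$ topology, the periodic orbits are dense in $M$.

**Theorem 4.** Let $Y$ be a compact regular component of a level set of a smooth function on a symplectic four-manifold $(M,\Omega)$. If $[\Omega|_Y]$ is rational, then almost every nearby level carries a periodic orbit.

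Theorem 4 is due to Hofer–Zehnder and Struwe in $\mathbb R^{2n}$ [HZ, St]. It was known in other manifolds under global hypotheses on $M$; see [HZ, FH, P2]. Herman's example shows that rationality cannot be dropped from Theorems 1, 3 and 4. Vector fields with zeros are not covered by Theorem 2.

### Method

Taubes [T1] perturbs the Seiberg–Witten equations by $r\omega$, where $\omega$ is a self-dual harmonic form of variable length. He shows that an energy bound forces the curvature to concentrate, as $r\to\infty$, on pseudo-holomorphic curves. Section 2 adapts this idea to Hamiltonian structures, where the curvature concentrates on closed orbits.

For a general volume-preserving flow no energy bound is known, and the limit is only an invariant measure [T3]. Two new ingredients overcome this.

1. We cut off the perturbation in the direction $\nu$ when the energy is large. Critical points still solve the usual equations, for a nearby two-form. Only those of bounded energy can make a min-max value vary in that direction.
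2. We prove a Weyl law which shows that the min-max value does vary. It comes from a transport inequality in $r$ and an auxiliary parameter $s$, whose propagation speed $r^{-9/8}$ is integrable.

Differentiating min-max values in $r$ goes back to [T2]. Computing Weyl laws from reducible solutions follows [CHR, Su, CPZ]. Deducing closing lemmas from Weyl laws is Irie's idea [I1]. The main external input is monopole Floer homology [KM]; the facts used are stated in §3.2.

## 2. Estimates and concentration

Fix a metric on $Y$ and identify vectors with one-forms. We use the conventions of [KM]. Let $\mathfrak s$ be a spin$^c$ structure with Clifford multiplication $\rho$. Put
$$\sigma(v)=-i\rho(v),\qquad q(\psi)(v)=\langle\sigma(v)\psi,\psi\rangle .$$
Then $|q(\psi)|=|\psi|^2$ and $\sigma(q(\psi))\psi=|\psi|^2\psi$. For a spin$^c$ connection $B$, let $F=\frac i2F_{B^t}$, where $B^t$ is the determinant connection. This real closed two-form represents $\pi c_1(\mathfrak s)$, and
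$$D_B^2=\nabla_B^*\nabla_B+\tfrac14\mathrm{scal}-\sigma(*F).\tag{1}$$

Let $\mathcal W$ be a $C^\infty$-compact set of Hamiltonian structures. For $\varpi\in\mathcal W$ and $r\ge1$, consider
$$*F=r\,(*\varpi-q(\psi)),\qquad D_B\psi=0.\tag{2}$$

Constants $C$, and those implicit in $O(\cdot)$, depend only on the metric, on $\mathcal W$, and on the fixed data of §3.1. They are **independent of $r$, of $\mathfrak s$, of the solution, and of the parameter $R$ introduced later**.

Put $m=|\varpi|$ and $v=*\varpi/m$. Write $\psi=\alpha+\beta$ according to the eigenvalues $+1$ and $-1$ of $\sigma(v)$. Set $w=m-|\alpha|^2$ and $\Delta=d^*d$.

**Lemma 5.** Every solution of (2) satisfies:

(a) $|\nabla_B^i\psi|\le C_ir^{i/2}$ and $|\nabla^iF|\le C_ir^{1+i/2}$ for all $i\geq0$.

(b) $|\beta|^2\le Cr^{-1}w+Cr^{-2}$. In particular $w\ge-C/r$.

(c) $\big|{*F}-r|w|v\big|\le C(1+r|w|)^{1/2}$.

(d) $|dw(v)|\le C$. Wherever $w\le m/2$, we have $\frac12\Delta w+r|\alpha|^2w\le C(1+|dw|^2)$.

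*Proof.* By (1),
$$\nabla_B^*\nabla_B\psi+r(|\psi|^2-m\sigma(v))\psi=O(|\psi|).$$
The maximum principle gives $|\psi|\le C$, hence $|F|\le Cr$. Rescale balls of radius $r^{-1/2}$ to unit size. Elliptic regularity in a local Coulomb gauge then gives (a).

For (b) we follow [T1, §3c]. Let $\nabla'$ be the projected connection on the two eigenbundles. It differs from $\nabla_B$ by an off-diagonal term that is independent of $B$ and has bounded derivatives. Hence
$$\begin{aligned}\nabla'^*\nabla'\alpha+r(|\beta|^2-w)\alpha&=O(1+|\nabla'\beta|),\\ \nabla'^*\nabla'\beta+r(|\psi|^2+m)\beta&=O(1+|\nabla'\alpha|).\end{aligned}\tag{3}$$
Pair these equations with $\alpha$ and $\beta$ respectively. For a fixed constant $A$ we get
$$\tfrac12\Delta w+r|\alpha|^2w=|\nabla'\alpha|^2+r|\alpha|^2|\beta|^2+O(1+|\nabla'\beta|),\tag{4}$$
$$\tfrac12\Delta|\beta|^2+r(|\alpha|^2+\tfrac m2)|\beta|^2+|\nabla'\beta|^2\le Ar^{-1}(1+|\nabla'\alpha|^2).$$
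Thus $\phi=|\beta|^2-Aw/r$ satisfies
$$\tfrac12\Delta\phi+r|\alpha|^2\phi+\tfrac12rm|\beta|^2\le C/r .$$
Consider a positive maximum of $\phi$. If $w\ge0$ there, then $\phi\le|\beta|^2\le Cr^{-2}$. If $w<0$ there, then $|\alpha|^2>m$, and again $\phi\le Cr^{-2}$. This proves (b).

The $v$-component of $*F$ is $r(w+|\beta|^2)$, and the perpendicular component has norm $2r|\alpha||\beta|$. So (b) implies (c).

By (a), (b) and (3), we have $|\beta|\le Cr^{-1/2}$ and $|\nabla'^*\nabla'\beta|\le Cr^{1/2}$. The interior gradient estimate on balls of radius $r^{-1/2}$ gives $|\nabla'\beta|\le C$. In a suitable orthonormal frame $e_1,e_2,v$, the two components of the Dirac equation now give
$$|\nabla'_v\alpha|\le C,\qquad|\nabla'_{e_1}\alpha+i\nabla'_{e_2}\alpha|\le C .$$
The first inequality bounds $dw(v)$. Where $|\alpha|^2\ge m/2$, write $\nabla'_{e_l}\alpha=z_l\alpha$. The real parts of $z_1,z_2$ are $O(1+|dw|)$. By the second inequality, so are their imaginary parts. Substituting into (4) proves (d). ∎

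Suppose $\theta$ ranges over a compact set of one-forms with $\theta\wedge\varpi>0$ for all $\varpi\in\mathcal W$. Then (c) gives
$$\int\theta\wedge F\ \ge\ C^{-1}\|F\|_{L^1}-C.\tag{5}$$

**Proposition 6.** Let $(B_n,\psi_n)$ solve (2), with $r_n\to\infty$, $\varpi_n\to\varpi$ and $\sup_n\|F_n\|_{L^1}<\infty$. After passing to a subsequence, there are finitely many closed orbits $\gamma_i$ of $\varpi$ (possibly none), weights $a_i>0$, and a measurable one-form $e$ with $|e|\le C$, such that for every one-form $\nu$,
$$\int\nu\wedge F_n\ \longrightarrow\ \sum_ia_i\int_{\gamma_i}\nu+\int_Y\langle\nu,e\rangle .$$
The constant $C$ does not depend on $\sup_n\|F_n\|_{L^1}$.

*Proof.* By Lemma 5(c), the measures $r_n|w_n|\,d\mathrm{vol}$ have bounded mass, and the forms $*F_n-r_n|w_n|v_n$ are bounded in $L^2$. Pass to a subsequence along which both converge weakly, and call the limit measure $\mathfrak m$. Assume also that the sets $\Sigma_n=\{w_n\ge m_n/2\}$ converge in the Hausdorff sense to a compact, possibly empty, set $\Sigma$.

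*Away from $\Sigma$.* Suppose a small ball of radius $\delta$ about $x$ misses $\Sigma_n$. Put $\varrho=\operatorname{dist}(x,\cdot)$. Choose $A_\delta$, independent of $n$, so that $w_n-A_\delta\varrho^4$ attains its maximum over the ball at an interior point. At that point Lemma 5(d) gives $r_nw_n\le C+C_\delta\varrho^2$. Therefore
$$w_n(x)\le\sup_{\varrho\geq0}\Big(\frac{C+C_\delta\varrho^2}{r_n}-A_\delta\varrho^4\Big)\le\frac C{r_n}+\frac{C'_\delta}{r_n^2}.$$
So on each compact subset of $Y\setminus\Sigma$ we eventually have $r_n|w_n|+|F_n|\le C$, with $C$ independent of the subset.

*Near $\Sigma$.* We have $|dw_n|\le Cr_n^{1/2}$ and $|dw_n(v_n)|\le C$. Fix a small $\delta_0>0$. Take the ball of radius $\delta_0r_n^{-1/2}$ about a point of $\Sigma_n$, and flow it along $v_n$ for times in $[-\delta_0,\delta_0]$. The resulting tube has volume at least $1/(Cr_n)$, and $w_n\ge1/C$ on it.

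It follows that for each $x\in\Sigma$, the orbit segment $I_x$ of length $2\delta_0$ centered at $x$ has $\mathfrak m(I_x)\ge1/C$. A maximal disjoint family of these segments is therefore finite. Tripling their lengths gives a finite union $\Gamma$ of compact orbit segments that contains $\Sigma$.

*The limit.* Since $\Gamma$ has volume zero, the weak limit of $*F_n$ has the form $v\,\mathfrak m|_\Gamma+e$ with $|e|\le C$. It is divergence-free because $dF_n=0$.

Let $\chi_\delta$ equal $1$ near $\Gamma$, be supported within distance $\delta$ of $\Gamma$, and satisfy $|d\chi_\delta|\le C/\delta$. Its support has volume at most a constant times $\delta^2$. Test the limit against $d(\chi_\delta f)$ and let $\delta\to0$. We get $\int_\Gamma df(v)\,d\mathfrak m=0$ for every smooth $f$.

So $\mathfrak m|_\Gamma$ is a finite invariant measure for the flow of $v$, carried by finitely many orbits. A finite invariant measure gives a nonperiodic orbit measure zero. On a periodic orbit it is a multiple of arclength. ∎

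Now fix a base connection $B_0$ with two-form $F_0$. Write $B=B_0-ia$, so that $F=F_0+da$. Define
$$\mathrm{cs}(a)=\int a\wedge(da+2F_0).$$

**Lemma 7.** (a) $\left|\int a\wedge da\right|\le C\|da\|_{L^\infty}^{2/3}\|da\|_{L^1}^{4/3}$.

(b) Suppose $F$ and $F_0$ satisfy the bounds of Lemma 5(a). For each fixed $A$, the operators $D_B$ and $D_{B_0}$ have $O(r^{3/2})$ eigenvalues in $[-Ar^{1/2},Ar^{1/2}]$. The complex spectral flow from $D_{B_0}$ to $D_B$ equals $\mathrm{cs}(a)/8\pi^2+O(r^{3/2})$.

*Proof.* (a) As in [T2], replace $a$ by its coexact part. This part is bounded at $x$ by $C\int|da|\operatorname{dist}(x,\cdot)^{-2}$. Splitting the integral at distance $\delta$ gives the bound $C(\delta\|da\|_{L^\infty}+\delta^{-2}\|da\|_{L^1})$. Optimize in $\delta$.

(b) Multiply the metric by $r$. The manifold and the connection then have uniformly bounded geometry, the volume is $O(r^{3/2})$, and the Dirac operator is $D=r^{-1/2}D_B$. Heat kernel bounds give $\operatorname{Tr}e^{-D^2}=O(r^{3/2})$. This proves the eigenvalue count.

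By Bismut–Freed [BF],
$$\eta(D)=\pi^{-1/2}\int_0^\infty\tau^{-1/2}\operatorname{Tr}(De^{-\tau D^2})\,d\tau .$$
For $\tau\le1$ the pointwise trace is $O(\tau^{1/2})$, with a constant controlled by the local geometry. The integral over $\tau\ge1$ contributes at most $\operatorname{Tr}e^{-D^2}$. Thus $\eta(D_B)=\eta(D)=O(r^{3/2})$. This is the Cheeger–Gromov–Ramachandran bound [Ra]; compare [Sa]. The same argument applies to $B_0$.

By [APS], the spectral flow is $\mathrm{cs}(a)/8\pi^2$ plus the change in $\frac12(\eta+\dim\ker)$. ∎

## 3. A nonlinear perturbation and its min-max value

### 3.1. The functional

Fix a rational Hamiltonian structure $\omega$ and a one-form $\nu$. Fix also a smooth family of one-forms $\lambda_s$ with $\lambda_0=0$, such that $\lambda:=\dot\lambda_0$ satisfies $\lambda\wedge\omega>0$. We treat two cases, each with a large parameter $R$.

- **Case (E).** Here $\omega=d\mu$, and the helicity $\mathrm{Hel}(\omega)=\int\mu\wedge d\mu$ equals $1$. Take $\mathfrak s$ induced by a spin structure, and $F_0=0$. The allowed values of $R$ are specified in §3.3.
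- **Case (N).** Here $[\omega]\ne0$. Let $R>0$ be such that $R[\omega]/2\pi$ is integral. Twisting a spin structure by a line bundle gives $\mathfrak s$ and $B_0$ with $F_0=R\omega$.

Let
$$\mathcal W=\{\omega+d(\lambda_s+\zeta_0\lambda+\zeta_1\nu):|s|,|\zeta_0|,|\zeta_1|\le\epsilon_0\}.$$
Choose $\epsilon_0$ so small that $\dot\lambda_s\wedge\varpi>0$ for all $|s|\le\epsilon_0$ and $\varpi\in\mathcal W$. In case (E), require also that $\mathrm{Hel}\in[\frac12,2]$ on $\mathcal W$. Define
$$y=(y_0,y_1)=R^{-1}\Big(\int\lambda\wedge F,\ \int\nu\wedge F\Big).$$

By Lemma 5(a), for all solutions of (2) with $r\le2R$, the point $y$ lies in a fixed ball independent of $R$. Choose a smooth compactly supported $\chi:\mathbb R^2\to[0,1]$ equal to $1$ near that ball. Put $\Phi(y)=\chi(y)y_1$. Choose $0<\epsilon\le\epsilon_0$ with $\epsilon\sup|\nabla\Phi|\le\epsilon_0$.

For $p=(r,s,t)$ with $|s|,|t|\le\epsilon$, define
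$$b(a)=\int a\wedge\omega,\qquad\mathcal A(a)=b(a)+\int\lambda_s\wedge F+tR\,\Phi(y),$$
$$\mathcal L_p(a,\Psi)=\tfrac12\mathrm{cs}(a)+\tfrac12\int\langle D_B\Psi,\Psi\rangle-r\mathcal A(a).$$
With $\Psi=\sqrt{2r}\,\psi$, the critical points of $\mathcal L_p$ are the solutions of (2) for
$$\varpi=\omega+d\big(\lambda_s+t\,\partial_0\Phi(y)\,\lambda+t\,\partial_1\Phi(y)\,\nu\big)\in\mathcal W.\tag{6}$$
The numbers $\partial_i\Phi(y)$ depend on the solution but are constant on $Y$. So Section 2 applies to every critical point.

Let $P$ be the set of these parameters $p$ with $r\ge1$ in case (E), and with $r>R$ in case (N).

A configuration is *reducible* if $\Psi=0$. Put $\xi=\lambda_s+t\nu$ and
$$V(s,t)=\int\xi\wedge\omega+\tfrac12\int\xi\wedge d\xi,\qquad W=\begin{cases}\sqrt{1+2V}&\text{in case (E)},\\ V&\text{in case (N)}.\end{cases}$$
In both cases $\partial_tW(0,0)=\int\nu\wedge\omega$.

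For $r\le2R$, formula (6) reads $\varpi=\omega+d\xi$. In case (E), the reducible critical points are then $a=r(\mu+\xi)$ plus a closed form. In case (N) they exist only for $r=R$, and are $a=R\xi$ plus a closed form. Their critical value is
$$\mathcal L^{\rm red}=-\tfrac12r^2W^2\ \text{ in case (E)},\qquad\mathcal L^{\rm red}=-R^2W\ \text{ in case (N)}.\tag{7}$$

### 3.2. Facts from monopole Floer homology

The functional $\mathcal L_p$ is the Chern–Simons–Dirac functional perturbed by a closed two-form and by a multiple of $\Phi(y)$. The latter is a compactly supported function of $\int a\wedge d\lambda$ and $\int a\wedge d\nu$. It is therefore a cylinder function, and so a tame perturbation [KM, §11]. In case (N), the perturbation is *balanced* for $r=R$, meaning that $\mathcal L_p$ is fully gauge invariant. It is *negatively monotone* for $r>R$ [KM, §29].

We add small perturbations $\mathfrak q$ from a large Banach space of tame perturbations [KM, §11.6], and write $G=\mathcal L_p+f_{\mathfrak q}$. The norm can be chosen so that
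$$|f_{\mathfrak q}|\le\|\mathfrak q\|,\qquad\|\nabla f_{\mathfrak q}\|_{L^2}\le\|\mathfrak q\|(1+\|\Psi\|_{L^2}).$$
We use $\mathbb Z/2$ coefficients and the following facts.

**(F1) Complexes** [KM, §§11, 12, 15, 22, 30]. For each $p$, a dense set of small $\mathfrak q$ is *regular*. Then $G$ has finitely many critical points modulo gauge. The complex computing $\widehat{HM}$ is generated by the irreducible critical points and by the boundary-unstable generators, which lie over the reducible ones. Critical points for a convergent sequence of pairs $(p,\mathfrak q)$ subconverge modulo gauge.

**(F2) Maps** [KM, §§22–25, 31]. The differential, the map $U$, and the map $\mathsf p:\widehat{HM}\to\overline{HM}$ count broken downward gradient trajectories. Those counted by $U$ are nonconstant. All generators for $\overline{HM}$ are reducible, and $\mathsf p$ commutes with $U$ on homology.

Continuation maps count broken solutions of $\dot x=-\nabla G_\tau(x)$. Here $G_\tau$ interpolates between two functionals for $\tau\in[0,1]$, up to an arbitrarily small further perturbation. For parameters in $P$ these maps induce canonical isomorphisms, which commute with $\mathsf p$ in case (E). In case (N) they also induce isomorphisms on $\widehat{HM}$, in each direction, between $r=R$ and $r>R$ [KM, Theorem 31.5.1 and its proof].

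**(F3) Degrees** [KM, §§14, 16]. A gauge representative of an irreducible generator has an integer degree. It is minus the real spectral flow from the unperturbed extended Hessian at $(B_0,0)$ to the extended Hessian of $G$ at the representative. The degree of a boundary-unstable generator is at most this quantity plus a constant depending on $Y$.

Gauge transformations $g$ change degrees by $-\langle[g]\cup c_1(\mathfrak s),[Y]\rangle$. Continuation maps preserve degree when representatives are carried along the trajectories.

**(F4) Nonvanishing in case (E).** The group $\overline{HM}$ is nonzero [KM, Corollary 35.1.3] and 2-periodic. The map $\mathsf p$ is an isomorphism in all sufficiently negative degrees.

**(F5) Nonvanishing in case (N).** For the balanced perturbation, $\overline{HM}\ne0$ and $U$ acts invertibly on it [CPPZ, §2.1]. For large $R$, the map $\mathsf p$ is an isomorphism, because the third group in the exact triangle vanishes [KM, Proposition 3.1.1 and Theorem 31.1.1]. All groups here are the uncompleted ones.

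### 3.3. The min-max value

In case (E), choose a class $\mathbf e$ of very negative degree $j$ with $\mathsf p(\mathbf e)\ne0$. Put $k=-2\pi^2j$ and $R=\sqrt{2k}$.

In case (N), choose a nonzero homogeneous class $\mathbf e$. Its degree is defined modulo the divisibility of $c_1(\mathfrak s)$, which is $O(R)$. Choose an integer lift $j=O(R)$ of this degree, and put $k=-2\pi^2j$.

In both cases $R$ can be arbitrarily large. We always evaluate functionals on gauge representatives of degree exactly $j$. This is unambiguous, because gauge transformations that preserve degree also preserve $\mathrm{cs}$ and $b$. For regular $(p,\mathfrak q)$ define
$$c(p,\mathfrak q)=\min_{\text{cycles }Z\text{ representing }\mathbf e}\ \ \max_{x\in Z}\ G(x).$$
Put $\Theta(x)=\frac12\mathrm{cs}(a)-k$.

**Proposition 8.** The limit $c(p)=\lim_{\mathfrak q\to0}c(p,\mathfrak q)$ exists and is locally Lipschitz on $P$. There is a constant $C_*$, independent of $R$, with the following properties. Let $K(p)$ be the set of critical points $x$ of $\mathcal L_p$ such that
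$$\mathcal L_p(x)=c(p),\qquad\Theta(x)\le C_*r^{3/2},\qquad\Theta(x)\ge-C_*r^{3/2}\ \text{ if $x$ is irreducible}.$$

(a) $K(p)$ is nonempty.

(b) For every smooth path $p(\tau)$ in $P$ and almost every $\tau$, there are $x_\pm\in K(p(\tau))$ with
$$(\partial_\tau\mathcal L_{p(\tau)})(x_-)\le\tfrac d{d\tau}c(p(\tau))\le(\partial_\tau\mathcal L_{p(\tau)})(x_+).$$

(c) In case (E), $c\ge\mathcal L^{\rm red}$ for $r\le2R$. In case (N), $c(r,s,t)\to\mathcal L^{\rm red}$ as $r\downarrow R$.

*Proof.* **Step 1: degrees.** Let $x$ be a limit of degree-$j$ generators for regular pairs tending to $(p,0)$. Near $x$, the extended Hessian is the direct sum of $D_B$ and a fixed operator on forms, plus three terms:

- a zeroth-order term of norm $O(\sup|\Psi|)=O(r^{1/2})$;
- a term of rank at most two, coming from $\Phi$;
- a term whose norm tends to zero.

By the eigenvalue count in Lemma 7(b), which also holds for the fixed operator, these terms change the spectral flow by $O(r^{3/2})$. Real spectral flow is twice complex spectral flow. So (F3) and Lemma 7(b) give
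$$j\le-\mathrm{cs}(a)/4\pi^2+Cr^{3/2}.$$
If $x$ is irreducible, they also give $j\ge-\mathrm{cs}(a)/4\pi^2-Cr^{3/2}$. These are the stated bounds on $\Theta$, and they fix $C_*$.

In the remaining steps, constants $C'$ may depend on $R$ and on a compact set of parameters. Unmarked norms of fields are $L^2$ norms.

**Step 2: Lipschitz continuity.** By (1), every configuration satisfies
$$\|{*F}+\tfrac12q(\Psi)\|^2+\|D_B\Psi\|^2=\|F\|^2+\|\nabla_B\Psi\|^2+\tfrac14\int\big(|\Psi|^4+\mathrm{scal}\,|\Psi|^2\big).$$
The left side is the squared norm of the unperturbed gradient. The other terms of $\nabla G$ have norm at most $C'(1+\|\Psi\|)$. Hence
$$\|F\|^2+\|\nabla_B\Psi\|^2+\|\Psi\|_{L^4}^4\le C'(1+\|\nabla G\|^2).\tag{8}$$

In case (E), $b=\int\mu\wedge F$. In case (N), (8) bounds $|G+(r-R)b|$ by $C'(1+\|\nabla G\|^2)$. So in both cases, on compact subsets of $P$,
$$|\partial_p\mathcal L_p|\le C'(1+|G|+\|\nabla G\|^2).$$

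Join two regular pairs at a small distance $\delta$ by a path of speed $O(\delta)$. Along a continuation trajectory, for $\tau\in[0,1]$,
$$\frac{dG_\tau}{d\tau}\le-\|\nabla G_\tau\|^2+C'\delta\,(1+|G_\tau|+\|\nabla G_\tau\|^2)\le C'\delta\,(1+|G_\tau|).$$
On the rest of a broken trajectory, $G$ does not increase. Thus $\operatorname{arsinh}G$ increases by at most $C'\delta$.

Apply this in both directions to optimal cycles. It shows that $\operatorname{arsinh}c(p,\mathfrak q)$ is locally Lipschitz. So $c$ extends to a locally Lipschitz function of all pairs $(p,\mathfrak q)$ near $P\times\{0\}$. By (F1), each value of $c$ is attained at a limit of degree-$j$ generators. In case (N), the bound on $G$ bounds $b$, so the gauge transformations in (F1) can be taken to preserve degree. With Step 1, this proves (a).

**Step 3: derivatives.** Restrict to a compact piece of the path. The universal irreducible and reducible critical sets are cut out transversely [KM, §§12.5–12.6]. By the Sard–Smale theorem and Sard's theorem, we can choose $\mathfrak q_n\to0$ such that, for almost every $\tau$, every critical point of $\mathcal L_{p(\tau)}+f_{\mathfrak q_n}$ is nondegenerate within its stratum (irreducible or reducible).

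The nondegenerate critical points lie on countably many smooth branches $x(\tau)$. The critical value along a branch has derivative $(\partial_\tau\mathcal L)(x(\tau))$. Two Lipschitz functions have the same derivative almost everywhere on the set where they agree. Hence $c_n(\tau)=c(p(\tau),\mathfrak q_n)$ satisfies
$$c_n'(\tau)=(\partial_\tau\mathcal L)(x_n(\tau))\quad\text{for almost every }\tau,$$
where $x_n(\tau)$ attains $c_n(\tau)$ and is a limit of degree-$j$ generators.

For fixed $\tau$, every subsequence of $x_n(\tau)$ subconverges to a point of $K(p(\tau))$, by Step 1. The functions $c_n$ are uniformly Lipschitz and converge to $c\circ p$. Fatou's lemma on subintervals gives
$$\liminf c_n'\le(c\circ p)'\le\limsup c_n'$$
almost everywhere. This proves (b).

**Step 4: reducibles.** Suppose $\mathsf p(\mathbf e)\neq0$. By (F2), every cycle representing $\mathbf e$ contains a generator whose value is at least some reducible critical value. Letting $\mathfrak q\to0$ proves (c) in case (E).

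In case (N), fix $p_0=(R,s,t)$. By (F5), the same lower bound holds at $p_0$ for every nonzero class. Conversely, suppose $G$ has $n$ irreducible critical points. The map $U$ never increases $G$, and it strictly decreases $G$ on irreducible generators. So every generator occurring in the image of $U^{n+1}$ has value at most the largest reducible critical value. By (F5), $U$ is invertible on homology. Hence, as $\mathfrak q\to0$, every nonzero homogeneous class at $p_0$ has min-max value $\mathcal L^{\rm red}+o(1)$.

It remains to pass to $r>R$. The critical values of $\mathcal L_{p_0}$ have measure zero, by local finite-dimensional reduction and Sard's theorem. Choose regular values $z_-<\mathcal L^{\rm red}<z_+$, as close together as we like.

We claim that $\|\nabla\mathcal L_{p_0}\|$ is bounded away from zero on the levels $z_\pm$. Otherwise, by (8), a sequence on one of these levels with gradient tending to zero would subconverge modulo gauge, weakly in $L^2_1$ and strongly in $L^4$. Its limit would be a critical point on that level.

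For data within distance $\delta$ of $(p_0,0)$, (8) gives
$$\|\nabla G_\tau-\nabla\mathcal L_{p_0}\|\le C'\delta\,(1+\|\nabla\mathcal L_{p_0}\|).$$
So for small $\delta$, continuation trajectories in either direction cannot cross the levels $\mathcal L_{p_0}=z_\pm$ upward.

Take $r>R$ close to $R$, and then $\mathfrak q$ sufficiently small. By (F2), $\mathbf e$ has a representative in $\{\mathcal L_{p_0}<z_+\}$ and none in $\{\mathcal L_{p_0}<z_-\}$. On the degree-$j$ generators, Step 1 bounds $\mathrm{cs}$, and Lemma 7(a) bounds $\int a\wedge da$. So $b$, and hence $\mathcal A$, is bounded uniformly as $r\downarrow R$. On these generators we therefore have
$$|G-\mathcal L_{p_0}|\le C'(r-R)+\|\mathfrak q\|.$$
Thus all limit points of $c(r,s,t)$ as $r\downarrow R$ lie in $[z_-,z_+]$. This proves (c). ∎

## 4. The Weyl law

Define
$$u(p)=\frac{k-c(p)}r,\qquad\ell(x)=\int\dot\lambda_s\wedge F .$$
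For $x\in K(p)$ we have $c=\frac12\mathrm{cs}-r\mathcal A$, so
$$u=\mathcal A-\Theta/r.\tag{9}$$
By Proposition 8(b), along a smooth path the derivative $du/d\tau$ lies almost everywhere between the values, at two points of $K(p(\tau))$, of
$$\dot r\,\frac\Theta{r^2}+\dot s\,\ell+\dot t\,R\,\Phi(y).\tag{10}$$
In particular, (5) gives $\partial_su\ge-C$.

**Proposition 9.** For large $R$, and all $r\ge2R$, $|s|\le\epsilon/2$ and $|t|\le\epsilon$,
$$|u(r,s,t)-R\,W(s,t)|\le CR^{7/8}.$$

*Proof.* **Step 1: the value at $r=2R$.** We show that, for $|s|,|t|\le\epsilon$,
$$u(2R,s,t)=RW+O(R^{1/2}).\tag{11}$$

In case (N) there are no reducibles for $r>R$, so $|\partial_ru|\le C_*r^{-1/2}$. By (7) and Proposition 8(c), $u\to RW+k/R$ as $r\downarrow R$. Since $k=O(R)$, (11) follows.

In case (E), for $1\le r\le2R$ we have
$$u\le u^{\rm red}:=\frac{R^2}{2r}+\frac{rW^2}2 .$$
The minimum of $u^{\rm red}$ is $RW$, attained at $r=R/W\in[1,2R]$. Since $\partial_ru\le C_*r^{-1/2}$ holds whether or not $K(p)$ contains reducibles, we get the upper bound in (11).

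At $r=1$, all solutions have $|\mathrm{cs}|\le C$, while $k=R^2/2$ is large. So $K(1,s,t)$ contains only reducibles, and $u=u^{\rm red}$ there. Let $r_1$ be the last point of $[1,2R]$ at which $u=u^{\rm red}$. Then $u(r_1,s,t)\ge RW$. For $r\in(r_1,2R]$, the set $K(p)$ contains no reducibles, so $\partial_ru\ge-C_*r^{-1/2}$. This gives the lower bound in (11).

**Step 2: a bound on $\Theta$ that is linear in $\ell$.** Let $r\ge2R$ and $x\in K(p)$. Then $x$ is irreducible. This is clear in case (N). In case (E), a reducible would have
$$\Theta=\tfrac12r^2\,\mathrm{Hel}(\varpi)-\tfrac12R^2\ge r^2/8>C_*r^{3/2}.$$
Hence $|\Theta|\le C_*r^{3/2}$.

Put $N=\ell+R+|u|$. For large $R$, (5) gives $N\ge R/2$ and $\|F\|_{L^1}+R+|u|\le CN$. By Lemmas 5(a) and 7(a),
$$\Big|\int a\wedge da\Big|\le Cr^{2/3}N^{4/3}.$$
The remaining terms of $\Theta$ are $-k=O(R^2)$ and, in case (N), $Rb$. By (9) and the definition of $\mathcal A$, we have $|b|\le C(N+r^{1/2})$.

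Since $R\le r$ and $R\le2N$, each of $R^2$, $RN$ and $Rr^{1/2}$ is $O(r^{2/3}N^{4/3})$. So $|\Theta|\le Cr^{2/3}N^{4/3}$. Interpolating the two bounds on $\Theta$ gives
$$|\Theta|\le(C_*r^{3/2})^{1/4}(Cr^{2/3}N^{4/3})^{3/4}=\Lambda\,r^{7/8}(\ell+R+|u|),\tag{12}$$
with $\Lambda$ independent of $R$.

**Step 3: transport.** Fix $s$ and $t$, and put $s_\pm(r)=s\pm8\Lambda r^{-1/8}$. For large $R$ and $r\ge2R$, these values lie in $[-\epsilon,\epsilon]$. Put $u_\pm(r)=u(r,s_\pm(r),t)$.

We have $\dot s_\pm=\mp\Lambda r^{-9/8}$. When (12) is inserted into (10), the terms containing $\ell$ cancel. This leaves, almost everywhere,
$$u_+'\le\Lambda r^{-9/8}(R+|u_+|),\qquad u_-'\ge-\Lambda r^{-9/8}(R+|u_-|).$$
So from $2R$ to any larger $r$, the function $\operatorname{arsinh}(u_+/R)$ increases by at most $CR^{-1/8}$. Likewise $\operatorname{arsinh}(u_-/R)$ decreases by at most $CR^{-1/8}$.

By (11), $u_\pm(2R)/R=W(s,t)+O(R^{-1/8})$. Therefore
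$$u_+(r)\le RW+CR^{7/8},\qquad u_-(r)\ge RW-CR^{7/8}.$$
Finally, $\partial_su\ge-C$ gives $u_-(r)-C\le u(r,s,t)\le u_+(r)+C$. ∎

## 5. Proofs of the theorems

Every exact Hamiltonian structure with nonzero helicity reduces to case (E). Indeed, reversing both the orientation of $Y$ and the sign of $\omega$ changes the sign of the helicity. It preserves the oriented orbits, the condition $\lambda\wedge\omega>0$, and the number $\int\nu\wedge\omega$. Under this change we replace $\lambda_s$ by $-\lambda_{-s}$. A positive rescaling then makes the helicity $1$.

### Proof of Theorem 1

If $\omega$ is exact with zero helicity, first replace it by $\omega+\delta\,d\lambda$ with $\delta>0$ small. The new helicity is $2\delta\int\lambda\wedge\omega+O(\delta^2)>0$. So we may assume that we are in case (E) or (N). Take $\lambda_s=s\lambda$.

Put $\kappa=\frac14\int\nu\wedge\omega$. Fix $t_0>0$, as small as we like, with
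$$W(0,t_0)-W(0,0)\ge2\kappa t_0.$$
By Proposition 9, for every sufficiently large $R$,
$$u(r,0,t_0)-u(r,0,0)>\kappa Rt_0\qquad\text{for all }r\ge2R.$$
By (10), for each such $r$ there are $t_r\in[0,t_0]$ and $x_r\in K(r,0,t_r)$ with $\Phi(y(x_r))\ge\kappa$. Since $\Phi=\chi y_1$ and $0\le\chi\le1$, this implies
$$\int\nu\wedge F_r\ge\kappa R\qquad\text{and}\qquad y(x_r)\in\operatorname{supp}\chi .$$
The second statement and (5) give the energy bound $\|F_r\|_{L^1}\le CR$.

Keep $R$ fixed and let $r\to\infty$. Along a subsequence, the forms (6) converge to
$$\varpi=\omega+d(\zeta_0\lambda+\zeta_1\nu),\qquad|\zeta_i|\le t_0\sup|\nabla\Phi| .$$
Proposition 6 gives closed orbits $\gamma_i$ of $\varpi$ and weights $a_i>0$ with
$$\sum_ia_i\int_{\gamma_i}\nu\ \ge\ \kappa R-C.$$
The constant $C$ is independent of $R$, so the right side is positive if $R$ was chosen large enough. Hence $\int_{\gamma_i}\nu>0$ for some $i$. ∎

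### Proof of Theorem 2

Let $\mathcal H$ be the Baire space of all Hamiltonian structures, or of those in a fixed rational class. Call a closed orbit *nondegenerate* if $1$ is not an eigenvalue of its linearized return map. Such orbits persist under perturbation.

Any closed orbit can be made nondegenerate by a small exact perturbation that keeps the orbit. To see this, choose a flow box in which $\omega=dx\wedge dy$ and the orbit is the $z$-axis. Add $\delta\,d(f\,dz)$, where $f$ is compactly supported and equals $g(z)(x^2+y^2)$ near the axis, with $\int g\neq0$. This composes the linearized return map with a rotation through an angle $\vartheta$ proportional to $\delta$. The trace becomes $A_1\cos\vartheta+A_2\sin\vartheta$, which is not identically $2$ near $\vartheta=0$.

For a one-form $\nu$ with $d\nu\not\equiv0$, let $\mathcal O_\nu\subset\mathcal H$ consist of those $\omega$ for which either $\int\nu\wedge\omega<0$, or some nondegenerate closed orbit $\gamma$ has $\int_\gamma\nu>0$. This set is open.

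It is also dense. First make $\omega$ rational, if necessary, by adding a small closed form. Next make $\int\nu\wedge\omega\neq0$ by adding a small exact form. If this integral is positive, apply Theorem 1 and then make the orbit nondegenerate.

Let $\mathcal N$ be a countable $C^0$-dense set of smooth non-closed one-forms. Take $\omega$ in the residual set $\bigcap_{\nu\in\mathcal N}\mathcal O_\nu$, and choose $\lambda$ with $\lambda\wedge\omega>0$. Suppose the current $\omega$ is not in the weak-$*$ closed convex cone generated by its closed orbits. By the Hahn–Banach theorem, there is a continuous one-form $\nu$ with $\int\nu\wedge\omega>0$ and $\int_\gamma\nu\le0$ for all closed orbits $\gamma$.

For small $\delta>0$, every $\nu'\in\mathcal N$ sufficiently close to $\nu-\delta\lambda$ has the same two properties. This contradicts $\omega\in\mathcal O_{\nu'}$. So $\omega$ lies in the closed cone. Pairing with $\lambda$ controls mass on this cone, and the weak-$*$ topology is metrizable on sets of bounded mass. Hence $\omega$ is the limit of a sequence of positive combinations of closed orbits. ∎

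### Proof of Theorem 3

Let $\iota:Y\to M$ be an embedding. A $C^\infty$-small exact perturbation of $\iota^*\Omega$ has the form $\iota^*(\Omega+d\theta)$, where $\theta$ is $C^\infty$-small and supported in a fixed compact neighborhood of $\iota(Y)$. Moser's argument gives a diffeomorphism $\varphi$, supported there and $C^\infty$-close to the identity, with $\varphi^*\Omega=\Omega+d\theta$. So the perturbation is induced by the nearby embedding $\varphi\circ\iota$.

It follows that the conditions $\iota^*\Omega\in\mathcal O_\nu$ define open dense sets of embeddings. The proof of Theorem 2 now gives (a).

For (b), fix a nonempty open set $O\subset M$. Consider the proper Hamiltonians that have a periodic orbit meeting $O$ which is nondegenerate within its level. They form an open set.

To prove density, perturb a given proper $h$ so that it is nonconstant on a ball in $O$. By Sard's theorem, some compact regular level component $Y$ meets $O$. Apply Theorem 1 to $\Omega|_Y$, with $\nu$ supported in $O\cap Y$, and make the resulting orbit nondegenerate. Then $h\circ\varphi^{-1}$ has the required orbit, provided the perturbation is small enough that $\varphi(\operatorname{supp}\nu)\subset O$. Intersecting over a countable basis of sets $O$ proves (b). ∎

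### Proof of Theorem 4

Identify a neighborhood of $Y$ with $I\times Y$, so that the levels are $\{s\}\times Y$. Write $\Omega=ds\wedge\theta_s+\omega_s$. Then $\dot\omega_s=d\theta_s$, and we orient $Y$ so that $\theta_s\wedge\omega_s>0$. Thus $\omega_s=\omega_0+d\lambda_s$, where $\lambda_s=\int_0^s\theta_\tau\,d\tau$.

In the exact case,
$$\tfrac d{ds}\mathrm{Hel}(\omega_s)=2\int\theta_s\wedge\omega_s>0,$$
so at most one level has zero helicity. The assertion is local in $s$ and ignores single levels. We may therefore assume that we are in case (E) or (N), and consider only $|s|\le\epsilon/2$. Take $\nu=0$ and $t=0$, and fix a large $R$.

We use Struwe's monotonicity argument [St]. For integers $n\ge2R$, put $u_n(s)=u(n,s,0)$. These functions satisfy $u_n'\ge-C$, and they are uniformly bounded by Proposition 9. By Fatou's lemma, $\liminf_nu_n'(s)<\infty$ for almost every $s$. For almost every such $s$, (10) and (5) give points $x_n\in K(n,s,0)$ with $\|F_n\|_{L^1}$ bounded along a subsequence.

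Suppose $\omega_s$ has no closed orbit. By Proposition 6, $F_n$ subconverges weakly to a two-form $T$ with $|T|\le C$, where $C$ is independent of $R$.

In case (N), $[T]=R[\omega]$, which is impossible for large $R$.

In case (E), $\mathcal A(x_n)=\int(\mu+\lambda_s)\wedge F_n$ has limit at most $C$. On the other hand, Lemma 7(a) gives $\Theta(x_n)/n\to0$. By (9) and Proposition 9, the same limit is at least $R/\sqrt2-CR^{7/8}$. This too is impossible for large $R$. ∎
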